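\documentclass[a4paper,10pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[width=15cm,height=22cm]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{example}[proposition]{Example}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\step}[1]{\medskip \noindent \emph{#1}.}

\title{Growth of the nilpotency class of Lie rings \\ with a fixed-point-free automorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

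\maketitle

\begin{abstract}
    A Lie ring or a finite group with a fixed-point-free automorphism of prime order $p$ is nilpotent, of class at most Higman's function $h(p)$.
    Since the work of Kreknin and Kostrikin in 1963, the known upper bounds have been doubly exponential in $p$ for the class, and exponential for the derived length.
    We prove that these are not the true orders of growth: the derived length and $\log_2 h(p)$ are both at most $4p^{1+\log_2 p}$.

    First, we fold the brackets of a graded Lie ring relative to a subring, and we measure the effect of adding one homogeneous component to this subring.
    This already extends a bound of Moens to all arithmetically-free supports, with no ordering assumption.

    Second, for gradings by the circle, we reduce modules whose support misses an arc to modules whose support misses an arc twice as long.
    Iterating this reduction gives the main estimate, in a form which depends only on the number of nonzero components.

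    Third, for automorphisms of any finite order $n$, we lower the exponent in Kreknin's bound from $n$ to $n/q + O(\log q \log n)$, where $q$ is the least prime factor of $n$.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Context and motivation}

Let $L = \bigoplus_{i \in \Z/n\Z} L_i$ be a graded Lie ring with $L_0 = 0$.
Such gradings arise from the eigenspaces of fixed-point-free automorphisms of order $n$ (see Appendix~\ref{sec:auto}).
Higman \cite{Higman} proved that, when $n = p$ is prime, $L$ is nilpotent of class bounded in terms of $p$.
Kreknin \cite{Kreknin} proved that, for any $n$, $L$ is solvable of derived length bounded in terms of $n$.
The best possible bounds are called \emph{Higman's function} $h(p)$ and \emph{Kreknin's function} $k(n)$.
Besides their role for fixed-point-free automorphisms, they govern the structure of finite $p$-groups having a $p$-automorphism with few fixed points (see \cite{JK}).

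One knows that $h(2) = 1$, $h(3) = 2$, $h(5) = 6$, $h(7) = 12$, and Higman's examples give $h(p) \geq (p^2-1)/4$ (see the introduction of \cite{Shumyatsky}).
The present paper concerns upper bounds.
The classical ones, due to Kreknin and Kostrikin \cite{Kreknin,KK}, are
\begin{equation} \label{eq:classical}
    k(n) \leq 2^{n-1}-1
    \quad \text{and} \quad
    h(p) \leq 1 + (p-1) + \dotsb + (p-1)^{k(p)-1}.
\end{equation}
Since also $k(p) \leq 1 + \log_2 h(p)$, the function $h$ is doubly exponential if and only if $k$ is exponential along the primes.
We address the question of whether this is the case.

The estimates \eqref{eq:classical} have been refined \cite{Shumyatsky,STW}, expressed in terms of the number $s$ of nonzero components \cite{Khukhro,Shalev}, and extended to other grading groups \cite{Moens1,Moens2}.
As far as we know, all previous general bounds remain exponential for the derived length and doubly exponential for the class.
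For instance, the recent work \cite{BM} relies on the class bound $s^{2^s}$.

Our approach has a parallel in the work of Beauchard, Le Borgne and Marbach \cite{BLM} on structure constants of free Lie algebras, where a direct reading of a classical induction also gives a doubly exponential estimate.
They improve it by means of \emph{relative foldings}: sub-brackets which are already well placed with respect to a reference element are treated as leaves, the Jacobi identity is applied over these leaves without opening them, and the induction counts leaves rather than length.
We borrow this terminology, with a graded subring as the reference.
Hall sets and the estimates of \cite{BLM} are not needed.

\subsection{Main results and plan of the paper}

The following quasi-polynomial bound answers the above question in the negative.

\begin{theorem} \label{thm:main}
    For every prime $p$,
    \begin{equation}
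        k(p) \leq 4 p^{1+\log_2 p}
        \quad \text{and} \quad
        h(p) \leq 2^{4 p^{1+\log_2 p}}.
    \end{equation}
    The second bound applies to the nilpotency class of every Lie ring, and of every finite group, with a fixed-point-free automorphism of order $p$.
\end{theorem}

We work in the setting introduced by Moens \cite{Moens1}.
A finite subset $X$ of an abelian group is \emph{arithmetically-free} when it contains no progression $x + \N y$ with $x, y \in X$.
Examples are the subsets of $\Z/p\Z$, and the finite subsets of torsion-free abelian groups, which do not contain $0$.

We recall the two classical arguments in Section~\ref{sec:classical}.
In Section~\ref{sec:folding}, we prove our key inequality, which compares foldings relative to two nested subrings.
Its first consequence holds for every abelian grading group.

\begin{theorem} \label{thm:any}
    Let $L$ be a Lie ring graded by an abelian group, whose support is arithmetically-free and has $s \geq 1$ elements.
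    Then $L$ is nilpotent of class at most $s^{2^{s-1}-1}$.
\end{theorem}

Moens obtained this bound in \cite{Moens1} when the support has a \emph{good ordering}, that is, a total order for which $x < x+y < y$ never occurs.
He raised there the problem of removing this assumption, by asking whether such an ordering always exists.
Theorem~\ref{thm:any} removes the assumption without deciding that combinatorial question.

In Section~\ref{sec:gap}, we study modules graded by the circle whose support misses an arc.
In Section~\ref{sec:refined}, we combine both tools to prove the next statement, from which Theorem~\ref{thm:main} follows.

\begin{theorem} \label{thm:circle}
    Let $A$ be an abelian group whose finite subgroups are cyclic.
    Let $L$ be an $A$-graded Lie ring whose support is arithmetically-free and has $s \geq 1$ elements.
    Then $L$ has derived length at most $4s^{1+\log_2 s}$ and class at most $2^{4s^{1+\log_2 s}}$.
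\end{theorem}

This covers the multiplicative group of any field, so it improves the bound $s^{2^s}$ for graded Lie rings used in \cite{BM,Moens2}.

In Section~\ref{sec:composite}, we turn to composite orders, for which $L$ need not be nilpotent.

\begin{theorem} \label{thm:composite}
    Let $n \geq 2$ and let $q$ be the least prime factor of $n$.
    Then
    \begin{equation}
        k(n) < 2^{\frac nq - 1} \, n^{2 \lceil \log_2 q \rceil}.
    \end{equation}
    In particular, $k(n) = O(n^2 2^{n/2})$.
\end{theorem}

We do not determine the exact growth of $h$ or $k$, and we do not obtain a polynomial bound for $k$.
Section~\ref{sec:open} discusses what remains to be done.

\subsection{Graded Lie rings and notations}

A Lie ring is a Lie algebra over $\Z$, so our results apply to Lie algebras over any commutative ring, with no restriction on dimension or characteristic.
We write $\gamma_1(L) := L$, $\gamma_{c+1}(L) := [L,\gamma_c(L)]$, $L^{(0)} := L$ and $L^{(d+1)} := [L^{(d)},L^{(d)}]$.
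Recall that $L^{(d)} \subset \gamma_{2^d}(L)$.
The set $\N$ contains $0$.

\begin{definition}[Gradings]
    Let $A$ be an abelian group.
    A Lie ring $L = \bigoplus_{a \in A} L_a$ and an $L$-module $M = \bigoplus_{i \in A} M_i$ are \emph{$A$-graded} when $[L_a,L_b] \subset L_{a+b}$ and $L_a M_i \subset M_{a+i}$.
    The \emph{support} of $M$ is $\supp M := \{ i \in A ; \enskip M_i \neq 0 \}$.
\end{definition}

\noindent
\textbf{From now on, every graded Lie ring satisfies $L_0 = 0$, and its subrings, ideals, modules and submodules are understood to be graded.}

\medskip

For $S \subset L$ and an additive subgroup $N \subset M$, let $SN$ be the subgroup generated by the elements $xv$ with $x \in S$ and $v \in N$.
Set $S^0 N := N$ and $S^{r+1} N := S(S^r N)$.
We regard $L$ as a module over itself, so that $L^r L = \gamma_{r+1}(L)$.
If $J$ is an ideal, each $J^r M$ is a submodule.
If $H$ is a subring, $L/H$ is an $H$-module.

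\begin{definition}[Length of an action]
    For an $L$-module $M$, let
    \begin{equation}
        \ell_L(M) := \inf \{ r \in \N ; \enskip L^r M = 0 \} \in \N \cup \{+\infty\}.
    \end{equation}
\end{definition}

Thus $\ell_L(L)$ is the class of $L$.
For every submodule $N$ of $M$,
\begin{equation} \label{eq:subadd}
    \ell_L(M) \leq \ell_L(M/N) + \ell_L(N).
\end{equation}

\begin{definition}[Admissible module]
    Let $s \geq 1$.
    An $L$-module $M$ is \emph{$s$-admissible} when $\supp M$ has at most $s$ elements and contains no progression $i + \N a$ with $a \in \supp L$.
\end{definition}

This property passes to submodules, to quotients, and to the restriction of the action to a subring.
It holds whenever $L$ and $M$ are both supported in the same arithmetically-free set with $s$ elements.

\subsection{Relative folding}

A \emph{bracket} is a binary tree whose leaves are labeled by homogeneous elements of $L$.
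Its \emph{length} $|b|$ is its number of leaves.
Its value, also written $b$, is a homogeneous element of $\gamma_{|b|}(L)$.
The next definition is modeled on \cite[Section~4.1]{BLM}.

\begin{definition}[Folding]
    Let $S$ be a set of homogeneous elements of $L$.
    The \emph{folding} of a bracket $b$ relative to $S$ is obtained by replacing each maximal sub-bracket whose value lies in $S$ by a leaf carrying this value.
    We say that $b$ \emph{folds over} $S$ when all the leaves of its folding lie in $S$.
\end{definition}

The values of the brackets which fold over $S$ generate additively the subring $\langle S \rangle$ generated by~$S$.
Whatever their original length, they act on a module through their folded leaves.

\begin{lemma} \label{lem:distrib}
    For every $L$-module $M$, one has $\langle S \rangle M = SM$.
\end{lemma}

\begin{proof}
    Let $b$ fold over $S$.
    We prove that $bM \subset SM$ by induction on the length of its folding.
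    If this length is $1$, then $b \in S$.
    Otherwise $b = [b_1,b_2]$, where $b_1$ and $b_2$ fold over $S$ with shorter foldings, and $bv = b_1(b_2 v) - b_2(b_1 v) \in b_1 M + b_2 M$ for every $v \in M$.
\end{proof}

\begin{definition}[Folding thresholds]
    For a subring $H$ of $L$, let
    \begin{equation}
        \theta_H(L) := \inf \{ c \geq 1 ; \enskip \gamma_{c+1}(L) \subset H \},
        \qquad
        \delta_H(L) := \inf \{ d \geq 0 ; \enskip L^{(d)} \subset H \}.
    \end{equation}
\end{definition}

When $H = \langle S \rangle$, every bracket longer than $\theta_H(L)$ can be rewritten as a sum of brackets which fold over $S$.
Note that $\theta_L(L) = 1$ and $\delta_L(L) = 0$.

\section{The two classical estimates} \label{sec:classical}

We present here the arguments behind \eqref{eq:classical}, in the forms needed later.
Section~\ref{ss:kreknin} shows where the exponential comes from.
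Section~\ref{ss:kk} converts folding thresholds into lengths of actions.

\subsection{Kreknin's elimination} \label{ss:kreknin}

Fix $n \geq 2$.
For a $\Z/n\Z$-graded Lie ring $L$ and $0 \leq g < n$, let $G_g(L) := \langle L_1 \cup \dotsb \cup L_g \rangle$.
Let $d_g$ be the supremum of $\delta_{G_g(L)}(L)$ over all such $L$.
Thus $d_{n-1} = 0$ and $d_0 = k(n)$.

\begin{lemma}[Kreknin \cite{Kreknin}] \label{lem:kreknin}
    For $1 \leq g < n$, one has $d_{g-1} + 1 \leq 2(d_g+1)$.
\end{lemma}

\begin{proof}
    We may assume that $d_g$ is finite.
    Let $G := G_g(L)$ and $K := L^{(d_g+1)} \subset [G,G]$.
    By Lemma~\ref{lem:distrib}, $[G,G] = \sum_{i=1}^g [L_i,G]$.
    Taking components of degree $g$ and using $L_0 = 0$,
    \begin{equation}
        K_g \subset \sum_{i=1}^{g-1} [L_i, L_{g-i}] \subset G_{g-1}(L).
    \end{equation}
    Hence $G_g(K) \subset G_{g-1}(L)$, and $L^{(2d_g+1)} = K^{(d_g)} \subset G_g(K) \subset G_{g-1}(L)$.
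\end{proof}

The previous bound is used twice, for $L$ and for $K$, each time one degree is eliminated.
After $n-1$ eliminations, this gives $k(n) \leq 2^{n-1}-1$.

\subsection{Products of commuting brackets} \label{ss:kk}

The following lemma is a version for modules of the subset-sum argument of Kreknin and Kostrikin \cite{KK}, which was adapted to arithmetically-free sets in \cite{Moens1}.

\begin{lemma} \label{lem:kk}
    Let $M$ be an $s$-admissible $L$-module and $c \geq 1$.
    If $\gamma_{c+1}(L) M = 0$, then $\ell_L(M) \leq sc$.
\end{lemma}

\begin{proof}
    Assume that $L^{sc} M \neq 0$.
    Then there is a nonzero product $b_1 \dotsb b_m v$, where $v \in M$ is homogeneous and the $b_i$ are brackets of total length $sc$.
    Choose one with $m$ minimal.
    Each $b_i$ has length at most $c$, so $m \geq s$.

    Exchanging two adjacent factors changes such a product by a product of $m-1$ brackets of total length $sc$, which vanishes by minimality.
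    So the order of the $b_i$ does not matter.
    Moving any chosen factors next to $v$, we see that every subproduct applied to $v$ is nonzero.
    Let $a_i \in \supp L$ be the degree of $b_i$.
    It follows that, for $0 \leq r \leq m$,
    \begin{equation}
        \Sigma_r := \deg v + \{0,a_1\} + \dotsb + \{0,a_r\} \subset \supp M.
    \end{equation}
    For $r \geq 1$, we have $\Sigma_r = \Sigma_{r-1} \cup (\Sigma_{r-1} + a_r)$.
    If $\Sigma_r = \Sigma_{r-1}$, this set contains $\deg v + \N a_r$, which admissibility excludes.
    Therefore $|\Sigma_m| \geq m+1 > s$, a contradiction.
\end{proof}

Up to a factor $s$, the length of an action is thus at most the folding threshold multiplied by the number of folded leaves which can act in succession.

\begin{proposition} \label{p:transfer}
    Let $M \neq 0$ be an $s$-admissible $L$-module and $H$ a subring of $L$.
    Then
    \begin{equation}
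        \ell_L(M) \leq s \, \theta_H(L) \, \ell_H(M).
    \end{equation}
\end{proposition}

\begin{proof}
    We may assume that $c := \theta_H(L)$ and $P := \ell_H(M)$ are finite.
    The ideal $J := \gamma_{c+1}(L)$ lies in $H$, so $J^P M = 0$.
    The $P$ modules $J^r M / J^{r+1} M$, for $0 \leq r < P$, are $s$-admissible and annihilated by $J$.
    We conclude by Lemma~\ref{lem:kk} and \eqref{eq:subadd}.
\end{proof}

\section{Folding relative to a growing subring} \label{sec:folding}

This section contains the inequality on which all our results rest.
We prove it in Section~\ref{ss:key}, and we deduce Theorem~\ref{thm:any} from it in Section~\ref{ss:any}.
The grading group is an arbitrary abelian group.

\subsection{Adding one homogeneous component} \label{ss:key}

For a subring $H$ of $L$ and $j \in \supp (L/H)$, let $H[j]$ be the subring generated by $H$ and $L_j$.
Then
\begin{equation} \label{eq:shrink}
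    \supp (L/H[j]) \subset \supp(L/H) \setminus \{ j \}.
\end{equation}
The idea is to let the reference subring depend on the degree of the element being rewritten.
In a bracket of degree $j$, a leaf of degree $j$ cannot be the outermost one, since the rest of the bracket would have degree $0$.
Such leaves can therefore be allowed at no cost.

\begin{proposition} \label{p:key}
    Let $H$ be a subring of $L$.
    Let $J$ be an ideal of $L$ such that $J \subset H[j]$ for every $j \in \supp(L/H)$.
    Then, for every ideal $I$ of $L$,
    \begin{equation} \label{eq:key}
        [J,I] \subset H + [H,I].
    \end{equation}
    Consequently, if $P := \ell_H(L/H)$ is finite, then $J^P L \subset H$.
\end{proposition}

\begin{proof}
    We check \eqref{eq:key} in each degree $j$.
    If $j \notin \supp(L/H)$, then $L_j \subset H$ and there is nothing to prove.
    Otherwise, $J \subset H[j]$.
    Lemma~\ref{lem:distrib}, applied to the module $I$, gives
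    \begin{equation}
        [J,I] \subset [H,I] + [L_j,I].
    \end{equation}
    The component of degree $j$ of $[L_j,I]$ is $[L_j,I_0] = 0$.
    Hence the component of degree $j$ of $[J,I]$ lies in $[H,I]$, which proves \eqref{eq:key}.

    Applying \eqref{eq:key} to the ideals $I = J^r L$, we obtain by induction that $J^r L \subset H + H^r L$ for every $r \in \N$.
    Finally, $H^P L \subset H$ by definition of $P$.
\end{proof}

\begin{corollary} \label{cor:key}
    Let $H \neq L$ be a subring of $L$.
    In both items, $j$ ranges over $\supp(L/H)$, which is assumed to be finite.
    \begin{enumerate}
        \item If $L$ is $s$-admissible as a module over itself, then
        \begin{equation} \label{eq:theta-rec}
            \theta_H(L) \leq s \, \ell_H(L/H) \, \max_j \theta_{H[j]}(L).
        \end{equation}
        \item If $\ell_H(L/H) < 2^e$ for some $e \in \N$, then
        \begin{equation} \label{eq:delta-rec}
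            \delta_H(L) \leq e + \max_j \delta_{H[j]}(L).
        \end{equation}
    \end{enumerate}
\end{corollary}

\begin{proof}
    We may assume that the right-hand sides are finite.
    Let $P := \ell_H(L/H) \geq 1$.
    \begin{enumerate}
        \item Let $c := \max_j \theta_{H[j]}(L)$ and $J := \gamma_{c+1}(L)$.
        By Proposition~\ref{p:key}, $J^P L \subset H$.
        Proposition~\ref{p:transfer}, applied to the module $L/J^P L$ and the subring $J$, gives $\ell_L(L/J^P L) \leq scP$.
        Thus $\gamma_{scP+1}(L) \subset J^P L \subset H$.

        \item Let $d := \max_j \delta_{H[j]}(L)$ and $J := L^{(d)}$.
        Since $2^e \geq P+1$, Proposition~\ref{p:key} gives $L^{(d+e)} = J^{(e)} \subset \gamma_{P+1}(J) \subset J^P L \subset H$. \qedhere
    \end{enumerate}
\end{proof}

In contrast with Lemma~\ref{lem:kreknin}, the threshold of the larger subring occurs only once in these inequalities.
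What remains is to estimate the action of $H$ on $L/H$.

\subsection{A first bound, valid for all grading groups} \label{ss:any}

The simplest estimate of an action only counts the nonzero components of the module.

\begin{proof}[Proof of Theorem~\ref{thm:any}]
    Fix an arithmetically-free set $X$ with $s$ elements.
    In this proof, all Lie rings and modules are supported in $X$, so all modules are $s$-admissible.
    For $1 \leq m \leq s$, let
    \begin{equation}
        P_m := \sup \{ \ell_L(M) ; \enskip |\supp M| \leq m \},
        \qquad
        \Theta_m := \sup \{ \theta_H(L) ; \enskip |\supp (L/H)| \leq m \},
    \end{equation}
    where $L$ varies as well as $M$ and $H$.
    We must bound $P_s$.

    \step{Initialization for $m = 1$}
    Since $L_0 = 0$, the action on a module with a single component is trivial, so $P_1 = 1$.
    If $\supp(L/H) = \{j\}$, then $H[j] = L$, and Proposition~\ref{p:key} with $J = L$ gives $[L,L] \subset H$.
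    So $\Theta_1 = 1$.
    This settles the case $s = 1$.

    \step{Induction for $m \geq 2$}
    Assume that $\Theta_{m-1}$ is finite.
    Let $|\supp M| \leq m$ and let $v \in M_i$ be nonzero.
    Its annihilator $H := \{ x \in L ; \enskip xv = 0 \}$ is a graded subring.
    If $a \in \supp(L/H)$, then $L_a v \neq 0$ and $a \neq 0$, so $i + a \in \supp M \setminus \{i\}$.
    Hence $|\supp(L/H)| \leq m-1$, and $\gamma_{c+1}(L) v = 0$ for $c := \Theta_{m-1}$.
    As $v$ is arbitrary, Lemma~\ref{lem:kk} gives $P_m \leq s \Theta_{m-1}$.
    By \eqref{eq:shrink} and \eqref{eq:theta-rec},
    \begin{equation}
        \Theta_m \leq s P_m \Theta_{m-1} \leq s^2 \Theta_{m-1}^2.
    \end{equation}
    Therefore $\Theta_m \leq s^{2^m-2}$ for $1 \leq m \leq s$.
    For $s \geq 2$, this yields $P_s \leq s \Theta_{s-1} \leq s^{2^{s-1}-1}$.
\end{proof}

\section{Modules whose support has a gap} \label{sec:gap}

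The bound just obtained is still doubly exponential, because passing from a module to an annihilator removes a single degree.
Here we prepare a more efficient passage.
We treat gradings by $\R$ in Section~\ref{ss:real}, and lift gradings by the circle to $\R$ in Section~\ref{ss:lift}.

\subsection{Gradings by the real line} \label{ss:real}

The proof below is the usual highest weight argument.
Since $L_0 = 0$, a nonempty product can never lead from the highest degree back to itself.

\begin{lemma} \label{lem:real}
    Let $L$ be an $\R$-graded Lie ring and $M$ an $L$-module with $|\supp M| \leq s$.
    Then $\ell_L(M) \leq 2^s-1$.
\end{lemma}

\begin{proof}
    We argue by induction on $s$, the case $M = 0$ being clear.
    Let $\sigma := \max \supp M$, and set
    \begin{equation}
        L_- := \bigoplus_{a < 0} L_a,
        \qquad
        N := \sum_{r \geq 1} L_-^r M_\sigma.
    \end{equation}
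    We claim that $L (L_-^r M_\sigma) \subset N$ for every $r \in \N$.
    For $r = 0$, this holds because $L_0 = 0$ and $L_a M_\sigma = 0$ for $a > 0$.
    Assume it for some $r$, and let $x \in L$, $y \in L_-$ and $w \in L_-^r M_\sigma$.
    Then
    \begin{equation}
        x(yw) = y(xw) + [x,y]w \in L_- N + N \subset N,
    \end{equation}
    which proves the claim.

    Thus $N$ and $M' := M_\sigma + N$ are submodules, and $LM' \subset N$.
    Both $N$ and $M/M'$ are supported in $\supp M \setminus \{\sigma\}$.
    By \eqref{eq:subadd} and the induction hypothesis, $\ell_L(M) \leq 2(2^{s-1}-1) + 1$.
\end{proof}

\begin{remark}
    Finitely generated torsion-free abelian groups embed in $\R$.
    So, for torsion-free grading groups, the class in Theorem~\ref{thm:circle} is even at most $2^s-1$.
\end{remark}

\subsection{Gradings by the circle} \label{ss:lift}

Let $\T := \R/\Z$ and let $\pi : \R \to \T$ be the projection.

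\begin{definition}[Gaps and small degrees]
    Let $L$ be a $\T$-graded Lie ring and $\rho > 0$.
    \begin{itemize}
        \item An $L$-module $M$ \emph{has a gap} $\rho$ when $\supp M \cap \pi(U) = \emptyset$ for some open interval $U$ of length~$\rho$.
        For $\rho > 1$, this means that $M = 0$.
        \item We denote by $L\{\rho\}$ the subring generated by the components $L_{\pi(a)}$ with $-\rho < a < \rho$.
    \end{itemize}
\end{definition}

The subring $L\{\rho\}$ usually contains elements of large degree too.
Its generators, however, cannot jump over a gap $\rho$ in either direction.

\begin{proposition} \label{p:gap}
    Let $M$ be an $L$-module with a gap $\rho$ and $|\supp M| \leq s$.
    Then
    \begin{equation}
        \ell_{L\{\rho\}}(M) \leq 2^s-1.
    \end{equation}
\end{proposition}

\begin{proof}
    We may assume that $M \neq 0$, so $\rho \leq 1$.
    Choose $t \in \R$ such that $\supp M$ misses the image of $(t-\rho,t)$.
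    The map $\pi$ is injective on $E := [t,t+1-\rho]$, and $\supp M \subset \pi(E)$.
    We obtain an $\R$-grading of the additive group $M$ by setting $\widetilde M_i := M_{\pi(i)}$ for $i \in E$, and $\widetilde M_i := 0$ otherwise.
    For $a \in \R$, let
    \begin{equation}
        \widetilde L_a := \{ x \in L_{\pi(a)} ; \enskip x \widetilde M_i \subset \widetilde M_{i+a} \text{ for all } i \in \R \}.
    \end{equation}
    Then $[\widetilde L_a, \widetilde L_b] \subset \widetilde L_{a+b}$ and $\widetilde L_0 \subset L_0 = 0$.
    So the external direct sum $\widetilde L := \bigoplus_a \widetilde L_a$ is an $\R$-graded Lie ring, which acts on $M$ through the natural morphism $\widetilde L \to L$.
    By Lemma~\ref{lem:real}, $\ell_{\widetilde L}(M) \leq 2^s-1$.

    Let $|a| < \rho$ and $i \in E$.
    Either $i+a \in E$, or $i+a \in (t-\rho,t) \cup (t+1-\rho,t+1)$, in which case $M_{\pi(i+a)} = 0$.
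    In both cases $L_{\pi(a)} \widetilde M_i \subset \widetilde M_{i+a}$.
    Hence $\widetilde L_a = L_{\pi(a)}$.
    The image of $\widetilde L$ in $L$ is therefore a subring containing $L\{\rho\}$, and the estimate follows.
\end{proof}

\section{A refined bound by doubling the gap} \label{sec:refined}

We now prove Theorems~\ref{thm:circle} and~\ref{thm:main}.
A module with a gap $\rho$ is controlled by the subring $L\{\rho\}$, and the quotient $L/L\{\rho\}$ has a gap $2\rho$, because generators of both signs are allowed.
Section~\ref{ss:doubling} turns this observation into an induction, and Section~\ref{ss:main} applies it to the adjoint module.

\subsection{Bound in terms of the gap} \label{ss:doubling}

\begin{theorem} \label{thm:refined}
    Let $X \subset \T$ be arithmetically-free, with $s \geq 2$ elements.
    Let $L$ be a $\T$-graded Lie ring and $M$ an $L$-module, both supported in $X$.
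    Assume that $M$ has a gap $\rho$, and let $r \in \N$ satisfy $2^r \rho > 1/2$.
    Then
    \begin{equation}
        \ell_L(M) \leq 2^{4s^{r+1}-3s}.
    \end{equation}
\end{theorem}

\begin{proof}
    We argue by induction on $r$, for all $L$, $M$ and $\rho$ at once.

    \step{Initialization for $r = 0$}
    Here $\rho > 1/2$, so $L\{\rho\} = L$.
    Proposition~\ref{p:gap} gives $\ell_L(M) \leq 2^s$, as required.

    \step{Induction for $r \geq 1$}
    Let $P := 2^{4s^r-3s}$.
    We may assume that $M \neq 0$.

    \step{Step 1: We bound the action on $L/H$ of every subring $H$ containing $L\{\rho\}$}
    The Lie ring $H$ and the $H$-module $L/H$ are supported in $X$.
    Moreover, $\supp(L/H)$ misses the image of $(-\rho,\rho)$, so $L/H$ has a gap $2\rho$.
    Since $2^{r-1}(2\rho) > 1/2$, the induction hypothesis gives
    \begin{equation} \label{eq:fibre}
        \ell_H(L/H) \leq P.
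    \end{equation}

    \step{Step 2: We bound the folding threshold}
    We claim that, for every subring $H \supset L\{\rho\}$,
    \begin{equation}
        \theta_H(L) \leq (sP)^m
        \quad \text{where} \quad m := |\supp(L/H)|.
    \end{equation}
    If $m = 0$, then $H = L$ and $\theta_H(L) = 1$.
    If $m \geq 1$, each $H[j]$ contains $L\{\rho\}$ and has a smaller value of $m$ by \eqref{eq:shrink}.
    The claim follows by induction on $m$ from \eqref{eq:theta-rec} and \eqref{eq:fibre}.
    In particular,
    \begin{equation} \label{eq:threshold}
        \theta_{L\{\rho\}}(L) \leq (sP)^s.
    \end{equation}

    \step{Step 3: Conclusion}
    Propositions~\ref{p:transfer} and~\ref{p:gap}, together with \eqref{eq:threshold}, give $\ell_L(M) \leq s (sP)^s 2^s$, that is,
    \begin{equation}
        \log_2 \ell_L(M) \leq s + (s+1) \log_2 s + 4s^{r+1} - 3s^2.
    \end{equation}
    For $s \geq 2$, we have $\log_2 s \leq s-1$ and $s \leq 2(s-1)$.
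    Hence
    \begin{equation}
        s + (s+1)\log_2 s \leq (s+3)(s-1) \leq 3s^2-3s,
    \end{equation}
    so $\log_2 \ell_L(M) \leq 4s^{r+1}-3s$.
\end{proof}

\subsection{Proof of the main upper bound} \label{ss:main}

As in Shalev's work \cite{Shalev}, we embed the grading group in the circle.

\begin{proof}[Proof of Theorem~\ref{thm:circle}]
    If $s = 1$, then $L$ is abelian.
    Let $s \geq 2$.
    The subgroup of $A$ generated by $X := \supp L$ is isomorphic to $\Z^m \oplus \Z/n\Z$ for some $m \in \N$ and $n \geq 1$.
    It embeds in $\T$: send its generators to $\pi(\alpha_1), \dotsc, \pi(\alpha_m)$ and $\pi(1/n)$, where $1, \alpha_1, \dotsc, \alpha_m$ are linearly independent over the rationals.
    So we may assume that $A = \T$.

    The $s$ points of $X$ cut the circle into $s$ open arcs, so the module $L$ has a gap $1/s$.
    The integer $r := \lfloor \log_2 s \rfloor$ satisfies $2^r/s > 1/2$.
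    By Theorem~\ref{thm:refined}, the class $c$ of $L$ satisfies
    \begin{equation}
        \log_2 c \leq 4s^{1+\log_2 s} - 3s.
    \end{equation}
    Since $L^{(d)} \subset \gamma_{2^d}(L)$, the derived length is at most $1 + \log_2 c \leq 4s^{1+\log_2 s}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
    The support of a $\Z/p\Z$-graded Lie ring with $L_0 = 0$ has fewer than $p$ elements.
    It is arithmetically-free, since every progression with a nonzero increment contains $0$.
    The bounds on $k(p)$ and $h(p)$ thus follow from Theorem~\ref{thm:circle}.
    The assertion on automorphisms follows from Lemma~\ref{lem:auto}.
\end{proof}

\section{Automorphisms of composite order} \label{sec:composite}

This section is devoted to Theorem~\ref{thm:composite}.
We fix $n \geq 2$, with least prime factor $q$, and identify $\Z/n\Z$ with $\pi(\frac 1n \Z) \subset \T$.
All Lie rings and modules below are $\Z/n\Z$-graded.
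They need not be admissible, as the following example shows.

\begin{example}
    For $n = 4$, let $L$ have a basis $e_1, e_2, e_3$, with $e_i$ of degree $i$, such that $[e_2,e_1] = e_3$, $[e_2,e_3] = e_1$ and $[e_1,e_3] = 0$.
    Then $L_0 = 0$, but $L$ is not nilpotent.
\end{example}

A gap larger than $1/q$ restores admissibility.
We double such gaps in Section~\ref{ss:large}, and rely on Kreknin's elimination for the remaining degrees in Section~\ref{ss:rest}.

\subsection{Bound for large gaps} \label{ss:large}

\begin{proposition} \label{p:composite}
    Let $\rho > 1/q$ and $r \in \N$ satisfy $2^r \rho > 1$.
    Let $H$ be a subring of $L$ such that $L/H$ has a gap $\rho$.
    Then $\delta_H(L) \leq n^{2r}-1$.
\end{proposition}

\begin{proof}
    We argue by induction on $r$, for all $L$, $H$ and $\rho$ at once.
    If $r = 0$, then $\rho > 1$, so $H = L$.
    Let $r \geq 1$ and $d := n^{2(r-1)}-1$.

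    \step{Step 1: We prove that $\ell_K(M) < 2^{n(d+1)}$ for every Lie ring $K$ and every $K$-module $M \neq 0$ with a gap $\rho$}
    A progression with a nonzero increment in $\Z/n\Z$ consists of at least $q$ equally spaced points of $\T$.
    It therefore meets the gap, so $M$ is $n$-admissible.
    Applying Proposition~\ref{p:transfer} to the pairs $K^{(i+1)} \subset K^{(i)}$, whose thresholds $\theta$ equal $1$, we get
    \begin{equation}
        \ell_K(M) \leq n^d \, \ell_{K^{(d)}}(M).
    \end{equation}
    Since $K/K\{\rho\}$ has a gap $2\rho$, the induction hypothesis gives $K^{(d)} \subset K\{\rho\}$.
    By Proposition~\ref{p:gap}, $\ell_K(M) < n^d 2^n \leq 2^{n(d+1)}$.

    \step{Step 2: Conclusion}
    For every proper subring $K$ of $L$ containing $H$, the $K$-module $L/K$ has a gap $\rho$.
    By Step~1 and \eqref{eq:delta-rec},
    \begin{equation}
        \delta_K(L) \leq n(d+1) + \max_j \delta_{K[j]}(L).
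    \end{equation}
    By \eqref{eq:shrink} and induction on $|\supp(L/K)| \leq n-1$, we obtain $\delta_H(L) \leq (n-1) n (d+1) \leq n^{2r}-1$.
\end{proof}

\subsection{Elimination of the remaining degrees} \label{ss:rest}

\begin{proof}[Proof of Theorem~\ref{thm:composite}]
    We use the notations of Section~\ref{ss:kreknin}.
    Let $g := n/q-1$ and $r := \lceil \log_2 q \rceil$.
    The quotient $L/G_g(L)$ vanishes in degrees $0, \dotsc, g$ modulo $n$.
    Its support thus misses the image of $(-\frac 1n, \frac{g+1}{n})$, an interval of length $\rho := \frac 1q + \frac 1n$.
    Since $2^r \rho > 1$, Proposition~\ref{p:composite} gives $d_g + 1 \leq n^{2r}$.
    Applying Lemma~\ref{lem:kreknin} $g$ times,
    \begin{equation}
        k(n) + 1 = d_0 + 1 \leq 2^g n^{2r}.
    \end{equation}
    The right-hand side equals $n^2 2^{n/2-1}$ when $n$ is even, and is at most $2^{n/3} n^{2+2\log_2 n}$ when $n$ is odd.
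    This gives the last assertion.
\end{proof}

\section{Perspectives and open problems} \label{sec:open}

Three questions are left open by our estimates.

\medskip

The first is whether $k(p)$, or equivalently $\log h(p)$, is bounded by a polynomial in $p$.
The proof of Theorem~\ref{thm:circle} involves about $\log_2 s$ doublings, and each one multiplies the logarithm of the bound by $s$, because of the exponent $s$ in \eqref{eq:threshold}.
Replacing this exponent by an absolute constant would give a polynomial bound.

\medskip

The second concerns integers with a small prime factor, such as powers of $2$, for which Theorem~\ref{thm:composite} is still exponential.
Proposition~\ref{p:key} holds for them, but $\ell_H(L/H)$ can be infinite when the gap is at most $1/q$.
Is $k(n) = 2^{o(n)}$ as $n$ ranges over all integers?

\medskip

The third is whether the bound of Theorem~\ref{thm:circle} holds for all abelian grading groups.
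Theorem~\ref{thm:any} shows that the doubly exponential bound requires no order on the support, whereas Section~\ref{sec:gap} depends on the geometry of the circle.

\appendix

\section{From automorphisms to gradings} \label{sec:auto}

The following reductions go back to \cite{Higman,Kreknin}.
We include their proofs for completeness.

\begin{lemma} \label{lem:auto}
    Let $p$ be a prime and $n \geq 2$.
    \begin{enumerate}
        \item A Lie ring with a fixed-point-free automorphism of order $p$ has class at most $h(p)$.
        \item A finite group with a fixed-point-free automorphism of order $p$ has class at most $h(p)$.
        \item A Lie ring with a fixed-point-free automorphism of order $n$ has derived length at most $2k(n)$.
    \end{enumerate}
\end{lemma}

\begin{proof}
    Let $\varphi$ be a fixed-point-free automorphism of a Lie ring $L$, with $\varphi^n = 1$.
    Let $\zeta$ be a primitive complex $n$-th root of unity.
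    Extend $\varphi$ to $\Z[\zeta] \otimes L$, and let $E_i$ be the kernel of $\varphi - \zeta^i$.
    As $\Z[\zeta]$ is free over $\Z$, $L$ embeds in $\Z[\zeta] \otimes L$ and $E_0 = 0$.
    So the external direct sum $E := \bigoplus_{i \in \Z/n\Z} E_i$ is a graded Lie ring in our sense.
    For $x \in L$,
    \begin{equation}
        nx = \sum_{i=0}^{n-1} x_i
        \quad \text{where} \quad
        x_i := \sum_{m=0}^{n-1} \zeta^{-im} \varphi^m(x) \in E_i.
    \end{equation}
    Thus $nL$ lies in the image of the natural morphism $E \to \Z[\zeta] \otimes L$.

    \step{First item}
    Here $n = p$, and the above gives $p^{c+1} \gamma_{c+1}(L) = 0$ for $c := h(p)$.
    On the subgroup $\{ x \in L ; \enskip px = 0 \}$, the injective map $\varphi-1$ satisfies $(\varphi-1)^p = 0$.
    So $L$ has no $p$-torsion, and $\gamma_{c+1}(L) = 0$.

    \step{Second item}
    By Thompson's theorem \cite{Thompson}, a finite group $G$ with a fixed-point-free automorphism $\varphi$ of prime order is nilpotent.
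    The map $x \mapsto x^{-1} \varphi(x)$ is injective, hence surjective, on each $\gamma_i(G)$.
    So $\varphi-1$ is surjective, hence injective, on each $\gamma_i(G)/\gamma_{i+1}(G)$.
    The first item then applies to the associated Lie ring $\bigoplus_i \gamma_i(G)/\gamma_{i+1}(G)$, which has the same class as $G$.

    \step{Third item}
    By the first paragraph, $L^{(k(n))}$ is annihilated by a power of $n$.
    It is thus the direct sum of its primary components, which are $\varphi$-stable ideals.
    Let $T$ be the component associated with a prime $u$, and write $n = u^a n'$ with $n'$ coprime to $u$.
    The automorphism $\varphi^{u^a}$ is fixed-point-free on $T$, because $\varphi^{u^a}-1 = (\varphi-1)^{u^a}$ on the elements annihilated by $u$.
    Its order divides $n'$, and $T$ has no $n'$-torsion.
    Hence $T = 0$ if $n' = 1$.
    Otherwise, the first paragraph shows that $T$ has derived length at most $k(n')$, and $k(n') \leq k(n)$ because $\Z/n'\Z$ embeds in $\Z/n\Z$.
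\end{proof}

\end{document}
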